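\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\cC{\mathcal{C}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cT{\mathcal{T}}
\def\ML{\mathcal{ML}}
\newcommand{\vv}[1]{\mathbf{#1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title{\bf Small gaps in the simple length spectrum and\\ Diophantine approximation on Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how close the lengths of two simple closed geodesics can be on almost every closed hyperbolic surface of genus $g$. The smallest gap between such lengths up to $L$ is $L^{13-12g}$, within a power of $\log L$, for all large $L$. We also count the gaps of each size to the same accuracy and find the Hausdorff dimension of the set of surfaces with abnormally small gaps. The proofs rest on a bi-Lipschitz form of the infinitesimal earthquake theorem and on a reduction to small linear forms on a non-degenerate manifold.
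\end{abstract}

\noindent{\small{\em Key words}: simple length spectrum, small gaps, Diophantine approximation on manifolds, measured laminations, Hausdorff dimension}

\medskip

\noindent{\small{\em AMS Subject classification}: 11J83, 32G15, 30F60, 57K20}

\section{Introduction}

Dolgopyat and Jakobson \cite{DJ} raised the problem of how close two different lengths of closed geodesics can be on a typical negatively curved surface. They showed that the gaps are at least exponential in the length if the surface is hyperbolic and its group has algebraic entries. They also showed that on a residual set of hyperbolic surfaces some gaps are smaller than any prescribed function of the length. As with rational approximation to real numbers, one is thus led to ask what happens almost everywhere.

This paper answers the question for \emph{simple} geodesics. Let $S$ be a closed oriented surface of genus $g\ge2$ and put
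$$
d=6g-6.
$$
Using Fenchel--Nielsen coordinates we identify the Teichm\"uller space $\cT$ of $S$ with $\R^d$, equipped with Lebesgue measure. For $X\in\cT$ let $\ell_\alpha(X)$ be the length of the geodesic isotopic to the essential unoriented simple closed curve $\alpha$, and define
$$
\delta_X(L)=\min\big\{|\ell_\alpha(X)-\ell_\beta(X)|:\ \alpha\ne\beta\text{ simple},\ \ \ell_\alpha(X),\ell_\beta(X)\le L\big\}.
$$
McShane and Parlier \cite{MP} proved that each equation $\ell_\alpha=\ell_\beta$ defines a hypersurface in $\cT$, so that $\delta_X(L)>0$ almost everywhere. See \cite{BCK} for an application to rigidity. Together with the metric result of \cite[\S5]{DJ} and the pigeonhole principle, this gives the following.

\medskip

\noindent\textbf{Theorem A\,:} {\it For almost every $X\in\cT$ there is a $C>0$ such that for all large $L$}
$$
e^{-CL^2}\le\delta_X(L)\le CL^{1-d}.
$$

Neither bound is close to the truth. We begin with the simplest of our results.

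\begin{theorem}\label{t1}
There is a constant $C=C(g)$ such that for almost every $X\in\cT$, every $\ve>0$ and all large $L$
\begin{equation}\label{main}
L^{1-2d}(\log L)^{-1-\ve}\ \le\ \delta_X(L)\ \le\ L^{1-2d}(\log L)^{C}.
\end{equation}
\end{theorem}

\begin{remark}
The results of \cite{DJ} concern all closed geodesics. There are exponentially many of those, and we make no claim about their gaps.
\end{remark}

\subsection{The random model}

The exponent in \eqref{main} is explained by Mirzakhani's count \cite{Mir}: the number $N$ of simple closed geodesics of length at most $L$ is asymptotic to a multiple of $L^d$. The smallest gap between $N$ independent random points of $[0,L]$ has order $L/N^2\asymp L^{1-2d}$, and about $\delta L^{2d-1}$ pairs of these points lie within $\delta$ of each other.

The closest result of this kind that we know of concerns eigenvalues. Blomer, Bourgain, Radziwi\l\l{} and Rudnick \cite{BBRR} proved that the smallest gap in the spectrum of almost every rectangle has the exponent predicted by the random model. For geodesics, Mirzakhani and Petri \cite{MirP} obtained a Poisson law in a different regime, where the length is bounded and the genus grows.

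\subsection{Main results}

Fix a non-empty set $\cC$ of simple closed curves that is invariant under the mapping class group, for instance all of them or all the separating ones. Let $N_X(L,\delta)$ be the number of pairs $\alpha\neq\beta$ in $\cC$ with $\ell_\alpha(X),\ell_\beta(X)\le L$ and $|\ell_\alpha(X)-\ell_\beta(X)|\le\delta$.

\begin{theorem}\label{t2}
There is a constant $C=C(g)$ such that for almost every $X\in\cT$, all large $L$ and all $\delta$ with $L^{1-2d}(\log L)^C\le\delta\le1$
$$
(\log L)^{-C}\ \le\ \frac{N_X(L,\delta)}{\delta L^{2d-1}}\ \le\ (\log L)^{C}.
$$
\end{theorem}

Given a non-increasing function $\Psi:(0,\infty)\to(0,\infty)$, write $\cL(\Psi)$ for the set of $X\in\cT$ at which infinitely many pairs $\alpha\ne\beta$ in $\cC$ satisfy
\begin{equation}\label{psi}
|\ell_\alpha(X)-\ell_\beta(X)|<\Psi\big(\max\{\ell_\alpha(X),\ell_\beta(X)\}\big).
\end{equation}
We denote $s$-dimensional Hausdorff measure by $\cH^s$.

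\begin{theorem}\label{t3}
There is a constant $C=C(g)$ with the following property. Let $0<\sigma\le1$, $s=d-1+\sigma$ and let $B\subset\cT$ be a ball. Then
$$
\cH^s(\cL(\Psi)\cap B)=\left\{\begin{array}{cl}
0&\text{if ~$\sum_{k\ge2} k^{2d-1}\big(\Psi(k)/k\big)^\sigma<\infty$},\\[2ex]
\cH^s(B)&\text{if ~$\sum_{k\ge2} k^{2d-1}\big(\Psi(k)/k\big)^\sigma(\log k)^{-C}=\infty$}.
\end{array}\right.
$$
\end{theorem}

\begin{corollary}
If $\Psi(k)=k^{-v}$ with $v\ge 2d-1$, then
$$
\dim\cL(\Psi)=d-1+\frac{2d}{v+1}.
$$
\end{corollary}

\begin{remark}
We expect Theorem~\ref{t3} to hold with $C=0$, but our method does not give this. Nor does it identify any particular surface that satisfies \eqref{main}.
\end{remark}

To rule out very small gaps we need to know that the graphs of two length functions are never close to tangent. Let $\ML$ be the space of measured laminations on $S$, with the piecewise linear metric $\dist$ described in \S\ref{prelim}. It is known that $\lambda\mapsto\nabla\ell_\lambda(X)$ is a homeomorphism of $\ML$ onto $\R^d$. We show that it is bi-Lipschitz.

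\begin{theorem}\label{t4}
Let $U\subset\cT$ be a closed ball. Then for all $\lambda,\mu\in\ML$ and all $X\in U$
$$
\dist(\lambda,\mu)\ \ll\ |\nabla\ell_\lambda(X)-\nabla\ell_\mu(X)|\ \ll\ \|\ell_\lambda-\ell_\mu\|_{C^2(U)}\ \ll\ \dist(\lambda,\mu),
$$
where the implied constants depend only on $U$.
\end{theorem}

\begin{remark}
The Lipschitz regularity of length functions goes back to Thurston \cite{Th} and Luo and Stong \cite{LS}. The point of Theorem~\ref{t4} is the first inequality.
\end{remark}

\begin{remark}
Small gaps are produced as follows. Near a Diophantine lamination, length is a linear function of the train track weights, up to a negligible error. For curves close to two such laminations, $\ell_\alpha-\ell_\beta$ is therefore an integer linear form in $2d$ analytic functions of $X$. These functions turn out to be linearly independent, so the estimate of Kleinbock and Margulis \cite{KM} applies. It remains to ensure that the integer vectors represent curves from $\cC$, rather than arbitrary multicurves. This is done by a second moment argument.
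\end{remark}

\section{Proof of Theorem~\ref{t4}}

\subsection{Preliminaries}\label{prelim}

We use the following standard description of $\ML$, see \cite{PH}. It is covered by the cones $V(\tau)$ of non-negative weights on finitely many trivalent maximal birecurrent train tracks $\tau$. After choosing a basis for the integer solutions of the switch conditions, we view $V(\tau)$ as a rational polyhedral cone in $\R^d$. Its integer points are the multicurves carried by $\tau$. Changes of chart and mapping classes are given by rational matrices on finitely many rational polyhedral cones.

Dehn--Thurston coordinates provide a homogeneous piecewise linear homeomorphism $\ML\to\R^d$. We let $\dist$ be the pull-back of the Euclidean metric and put $\|\lambda\|=\dist(\lambda,0)$. This metric is comparable with the Euclidean metric on each $V(\tau)$, and distinct multicurves are at distance $\gg1$.

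Length extends to a continuous function $\ell_\lambda(X)$ on $\ML\times\cT$, homogeneous in $\lambda$, and $\ell_\lambda(X)\asymp\|\lambda\|$ for $X$ in a compact set. We shall need three further facts.

\begin{itemize}
\item[(F1)] For every $X\in\cT$ the map $\lambda\mapsto\nabla\ell_\lambda(X)$ is a homeomorphism of $\ML$ onto $\R^d$. See \cite{K1} or \cite[Theorem~5.1]{Th}.
\item[(F2)] If $\lambda$ and $\mu$ together fill $S$, then $\ell_\lambda+\ell_\mu$ is a proper function on $\cT$. See \cite{K2}.
\item[(F3)] If $O\subset\ML$ is open and non-empty, then $\#(\cC\cap RO)\gg R^d$ for all large $R$. This follows from the equidistribution theorem of \cite{Mir}.
\end{itemize}

\subsection{An expansion of the length function}

Fix one of the tracks $\tau$ and a closed ball $U\subset\cT$. Expansions over train paths, like the next one, are a basic tool in the work of Bonahon \cite{B2}. The count of paths in the proof is in the spirit of Birman and Series \cite{BS}.

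\begin{lemma}\label{l1}
There are constants $c,C_0>0$ and homogeneous maps $E_r:V(\tau)\to C^2(U)$, $r\ge1$, such that $\ell_\mu=\sum_rE_r(\mu)$ for all $\mu\in V(\tau)$ and
\begin{itemize}
\item[\rm(i)] $E_r$ is linear on each of the chambers into which $V(\tau)$ is cut by the hyperplanes $q\cdot\mu=0$ with $q\in\Z^d$, $0<|q|\le C_0r$;
\item[\rm(ii)] $E_r$ is Lipschitz with constant $\ll e^{-cr}$.
\end{itemize}
\end{lemma}

\begin{proof}
Join every switch to a base point. Then each oriented branch $e$ defines an element of $\pi_1(S)$, whose holonomy $A_e\in\mathrm{SL}_2(\R)$ can be chosen to depend smoothly on $X$. For a train path $p=e_1\dots e_r$ put $A_p=A_{e_1}\cdots A_{e_r}$. Since $\tau$ is transversely recurrent, it is nearly geodesic in some hyperbolic metric \cite[\S1.4]{PH}. Hence train paths lift to quasi-geodesics, uniformly for $X\in U$. In terms of the Hilbert--Schmidt norm this gives
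\begin{equation}\label{qg}
\|A_p\|\gg e^{c_1r},\qquad \|A_{pp'}\|\gg\|A_p\|\,\|A_{p'}\|
\end{equation}
for some $c_1>0$, whenever $pp'$ is a train path. Define
$$
G(p)=2\log\|A_p\|,\qquad u(p)=G(p)-G(e_2\dots e_r),\qquad \psi(p)=u(p)-u(e_1\dots e_{r-1}),
$$
where $u$ is zero on the empty path.

Let $r\ge2$, $a=A_{e_1}$, $b=A_{e_r}$ and $M=A_{e_2\dots e_{r-1}}$. Then
$$
\psi(p)=2\log\frac{\|aMb\|\,\|M\|}{\|aM\|\,\|Mb\|}.
$$
The quotient would equal $1$ if $M$ had rank one. Now $M/\|M\|$ is within $O(\|M\|^{-2})$ of a matrix of rank one, and $a^{\pm1},b^{\pm1}$ are bounded. Thus $|\psi(p)|\ll e^{-2c_1r}$ on $U$. By the Leibniz rule and \eqref{qg}, the derivatives of $A_p$ of order $k\le4$ are $\ll r^k\|A_p\|$. Hence $\|\psi(p)\|_{C^4(U)}\ll r^4$. Interpolating between the two bounds, we get
\begin{equation}\label{psib}
\|\psi(p)\|_{C^2(U)}\ll r^2e^{-c_1r}.
\end{equation}

Consider a periodic train path $(e_i)$ of period $n$ representing a closed geodesic of length $\ell$. The sum $G_r=\sum_{i=1}^nG(e_i\dots e_{i+r-1})$ satisfies $G_r/r\to\ell$. Further,
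$$
G_r-G_{r-1}=\sum_{i=1}^nu(e_i\dots e_{i+r-1})=\sum_{k=1}^r\sum_{i=1}^n\psi(e_i\dots e_{i+k-1}).
$$
The right hand side converges as $r\to\infty$, and so its limit is $\ell$.

Given $\mu\in V(\tau)$, replace each branch by a foliated band whose width is its weight. Let $m_p(\mu)$ be the width of the set of leaves that follow $p$, and put
$$
E_r(\mu)=\tfrac12\sum_{p\text{ of length }r}m_p(\mu)\,\psi(p).
$$
The factor $\frac12$ accounts for the two orientations. We have shown that $\ell_\mu=\sum_rE_r(\mu)$ for integer $\mu$. In a common transverse coordinate along $p$, the band of $e_i$ occupies an interval $[a_i(\mu),b_i(\mu)]$, where $a_i$ and $b_i$ are integer linear forms with coefficients $O(r)$. Therefore
$$
m_p(\mu)=\max\big\{0,\ \min_ib_i(\mu)-\max_ia_i(\mu)\big\},
$$
which proves (i) and the continuity of $E_r$.

For generic $\mu$, the sets of leaves that follow different paths of length $r$ are separated by leaves that run into a cusp within $r$ steps. These cut the bands into $O(r)$ pieces in total. Hence only $O(r)$ of the functions $m_p$ are non-zero on a given chamber, and each has gradient $O(r)$. Together with \eqref{psib} this proves (ii). The expansion now extends to all $\mu$ by homogeneity and continuity.
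\end{proof}

Call $\lambda\in V(\tau)$ \emph{Diophantine} if $|q\cdot\lambda|\gg|q|^{-d}$ for all non-zero $q\in\Z^d$. Almost every $\lambda$ is Diophantine. The next lemma says that length is extremely flat at such a point. For the punctured torus, flatness in irrational directions was observed by McShane and Rivin \cite{MR}.

\begin{lemma}\label{l2}
Let $\lambda\in V(\tau)$ be Diophantine. Then there is a map $\omega_\lambda:\cT\to\R^d$ such that $\ell_\lambda=\lambda\cdot\omega_\lambda$ and
\begin{equation}\label{flat}
\|\ell_\mu-\mu\cdot\omega_\lambda\|_{C^2(U)}\ll\exp\big(-c\,|\mu-\lambda|^{-1/(d+1)}\big)
\end{equation}
for $\mu\in V(\tau)$ with $|\mu-\lambda|\le1$. The constants depend on $\lambda$ and $U$.
\end{lemma}

\begin{proof}
The point $\lambda$ is interior to a chamber of every $E_r$. Let $\mu\mapsto\mu\cdot\omega_\lambda$ be the sum over $r$ of the linear maps that agree with $E_r$ near $\lambda$. This is the derivative of $\mu\mapsto\ell_\mu$ at $\lambda$, so it does not depend on $U$. The hyperplanes in Lemma~\ref{l1}(i) are at distance $\gg r^{-d-1}$ from $\lambda$. Hence only the terms with $r\gg|\mu-\lambda|^{-1/(d+1)}$ contribute to $\ell_\mu-\mu\cdot\omega_\lambda$, and Lemma~\ref{l1}(ii) gives \eqref{flat}.
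\end{proof}

\begin{lemma}\label{l3}
Let $\lambda\in V(\tau)$ be Diophantine. Then $\omega_\lambda$ is an analytic diffeomorphism of $\cT$ onto an open convex cone in $\R^d$. It takes the Weil--Petersson form to a constant symplectic form that depends only on $\tau$.
\end{lemma}

\begin{proof}
This is a restatement of known results. The coordinates of $\lambda$ are linearly independent over $\Q$, so no leaf joins two cusps of $\tau$ and the support of $\lambda$ is a maximal lamination. Its transverse cocycles are the real solutions of the switch conditions, that is, the vectors of $\R^d$. The Thurston intersection form $\langle\cdot,\cdot\rangle$ on this space is non-degenerate and is determined by $\tau$.

By \cite{B2}, the derivative of length at $\lambda$ in a direction $a\in\R^d$ is the length of the cocycle $a$. By \cite{B1}, this length equals $\langle a,\sigma_\lambda(X)\rangle$, where $\sigma_\lambda(X)$ is the shearing cocycle, and $\sigma_\lambda$ is an analytic homeomorphism of $\cT$ onto an open convex cone. By \cite{SB}, the pull-back of $\langle\cdot,\cdot\rangle$ under $\sigma_\lambda$ is a fixed non-zero multiple of the Weil--Petersson form. Since $a\cdot\omega_\lambda=\langle a,\sigma_\lambda\rangle$, the lemma follows.
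\end{proof}

\subsection{Proof of Theorem~\ref{t4}}

By Lemma~\ref{l1}, the map $\mu\mapsto\ell_\mu\in C^2(U)$ is Lipschitz on each $V(\tau)$, and hence on $\ML=\R^d$. This gives the last inequality, and the middle one is trivial.

Fix $X\in U$ and let $\Phi(\mu)=\nabla\ell_\mu(X)$. By (F1), $\Phi$ is a homeomorphism of $\R^d$, and its Lipschitz constant is $\ll1$. By Lemma~\ref{l2}, its derivative at a Diophantine point $\lambda$, taken in the chart $V(\tau)$, is the transpose of $D\omega_\lambda(X)$. By Lemma~\ref{l3}, $|\det D\omega_\lambda(X)|$ equals the density of the Weil--Petersson volume at $X$ times a constant depending only on $\tau$. Consequently
$$
\|D\Phi\|\ll1\quad\text{and}\quad\|(D\Phi)^{-1}\|\ll1\quad\text{almost everywhere},
$$
uniformly for $X\in U$.

We finish with an argument familiar from the theory of maps of bounded length distortion \cite{MV}. By the analytic definition of quasiconformality \cite[\S34]{Va}, $\Phi$ is quasiconformal. Hence so is $\Phi^{-1}$, which is therefore absolutely continuous on almost every line parallel to an axis. Being Lipschitz, $\Phi$ takes null sets to null sets, so the derivative of $\Phi^{-1}$ is $\ll1$ almost everywhere. Thus $\Phi^{-1}$ is Lipschitz with constant $\ll1$, which is the first inequality. \qed

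\section{The convergence case}\label{conv}

In this section we prove the lower bound in Theorem~\ref{t1}, the upper bound in Theorem~\ref{t2} and the first case of Theorem~\ref{t3}. It suffices to work in a fixed closed ball $U$. For simple closed curves $\alpha\ne\beta$ and $0<\delta\le1$ let
$$
\Sigma(\alpha,\beta,\delta)=\{X\in U:|\ell_\alpha(X)-\ell_\beta(X)|\le\delta\}.
$$

\begin{lemma}\label{l4}
The set $\Sigma(\alpha,\beta,\delta)$ can be covered by $O(r^{1-d})$ balls of radius $r=\delta/\dist(\alpha,\beta)$.
\end{lemma}

\begin{proof}
By Theorem~\ref{t4} applied to a larger ball, $F=(\ell_\alpha-\ell_\beta)/\dist(\alpha,\beta)$ has gradient $\gg1$ and $C^2$-norm $\ll1$. So $U$ is covered by $O(1)$ cubes, on each of which one partial derivative of $F$ is $\gg1$ in absolute value. Divide such a cube into $O(r^{1-d})$ columns of width $r$ in the corresponding direction. In each column the set where $|F|\le r$ has diameter $O(r)$.
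\end{proof}

Simple closed curves form a uniformly separated subset of $\ML=\R^d$. Therefore
\begin{equation}\label{sum}
\sum_{\alpha\ne\beta,\ \|\alpha\|,\|\beta\|\ll L}\dist(\alpha,\beta)^{-\sigma}\ll L^{2d-\sigma}\qquad(0<\sigma\le1).
\end{equation}
Taking $\sigma=1$ and using Lemma~\ref{l4}, we obtain
\begin{equation}\label{mean}
\int_UN_X(L,\delta)\,dX\ll\delta L^{2d-1}.
\end{equation}

Let $L=2^j$. By \eqref{mean} with $\cC$ the set of all simple closed curves, the set where $\delta_X(L)\le L^{1-2d}j^{-1-\ve/2}$ has measure $\ll j^{-1-\ve/2}$. Likewise, the set where $N_X(L,\delta)>j^3\delta L^{2d-1}$ for at least one of the $O(j)$ dyadic values $\delta\in[L^{-2d},1]$ has measure $\ll j^{-2}$. Both bounds are summable over $j$. The Borel--Cantelli lemma and monotonicity in $L$ and $\delta$ give the required halves of Theorems~\ref{t1} and~\ref{t2}.

Finally, suppose that the first series in Theorem~\ref{t3} converges. If \eqref{psi} holds and the larger length lies in $[L,2L)$, then $X\in\Sigma(\alpha,\beta,\Psi(L))$ and $\|\alpha\|,\|\beta\|\ll L$. By Lemma~\ref{l4} and \eqref{sum}, for large $L$ these sets are covered by balls whose radii $r$ satisfy
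$$
\sum r^s\ll L^{2d-\sigma}\Psi(L)^\sigma.
$$
Since $\Psi$ is monotonic, the right hand side is summable over $L=2^j$. Hence $\cH^s(\cL(\Psi)\cap U)=0$.

\section{The divergence case}

The remaining assertions follow from the next statement. Here $2U$ denotes the ball concentric with $U$ of twice the radius.

\begin{proposition}\label{p1}
There is a constant $C_1=C_1(g)$ such that almost every $X_0\in\cT$ is the centre of arbitrarily small balls $U$ with the following property, for some unit vector $\vv e$. For almost every $X\in U$, all large $L=2^j$ and all $t=2^{-i}$ with
\begin{equation}\label{range}
L^{-2d}(\log L)^{C_1}\le t\le L^{-1},
\end{equation}
there are at least $tL^{2d}(\log L)^{-C_1}$ pairs $\alpha,\beta\in\cC$ such that $|\ell_\alpha(X)-\ell_\beta(X)|\le2tL$ and
\begin{equation}\label{shape}
L/4\le\ell_\alpha,\ell_\beta\le L,\qquad\partial_{\vv e}(\ell_\alpha-\ell_\beta)\asymp L\qquad\text{throughout }2U.
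\end{equation}
\end{proposition}

\subsection{A non-degenerate manifold}

By a theorem of Strenner \cite{St}, there is a pseudo-Anosov mapping class $\varphi$ of $S$ whose stretch factor $\kappa$ has algebraic degree $d$. By \cite{Fr}, the other conjugates of $\kappa$ have modulus at most $\vartheta\kappa$ for some $\vartheta<1$. Let $\lambda_\pm\in V(\tau_\pm)$ be measured laminations with $\varphi^{\pm1}(\lambda_\pm)=\kappa\lambda_\pm$.

On a rational polyhedral cone containing $\lambda_\pm$, the map $\varphi^{\pm1}$ is given by a rational $d\times d$ matrix $M_\pm$. Its characteristic polynomial must be the minimal polynomial of $\kappa$. Hence, up to a common factor, the coordinates of $\lambda_\pm$ form a basis of $\Q(\kappa)$ over $\Q$. Taking norms shows that $\lambda_\pm$ is Diophantine. In particular, it lies in no rational hyperplane, so the cone in question is a neighbourhood of $\lambda_\pm$. Diagonalising $M_\pm$, we find an open cone $O_\pm\ni\lambda_\pm$ on which $\varphi^{\pm1}=M_\pm$ and which is mapped into itself. We also find a linear form $\pi_\pm$ with $\pi_\pm(\lambda_\pm)=1$ and
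\begin{equation}\label{power}
M_\pm^n\mu=\kappa^n\big(\pi_\pm(\mu)\lambda_\pm+O(\vartheta^n|\mu|)\big)\qquad(\mu\in\R^d,\ n\ge0).
\end{equation}
We may assume that $\pi_\pm>0$ on $O_\pm$. Put $\omega_\pm=\omega_{\lambda_\pm}$ and
$$
\vv f=(f_1,\dots,f_{2d})=(\omega_+,-\omega_-):\cT\to\R^{2d}.
$$

\begin{lemma}\label{l5}
The analytic functions $f_1,\dots,f_{2d}$ are linearly independent over $\R$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l3}, the components of each of $\omega_\pm$ are independent. Suppose that a non-zero function $H$ is a linear form in $\omega_+$ and also a linear form in $\omega_-$. In either chart the Weil--Petersson form is constant, so the Poisson bracket of two linear forms is constant. As $\ell_{\lambda_\pm}=\lambda_\pm\cdot\omega_\pm$, it follows that $\ell_{\lambda_+}+\ell_{\lambda_-}$ is an affine function of time along every orbit of the Hamiltonian vector field of $H$.

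In the chart $\omega_+$ this vector field is constant and non-zero. A maximal orbit is therefore the intersection of a line with the open convex set $\omega_+(\cT)$, and it leaves every compact set at both ends. Since $\lambda_+$ and $\lambda_-$ fill $S$, (F2) shows that our affine function tends to $+\infty$ at both ends of an interval. This is impossible.
\end{proof}

By Lemma~\ref{l5} and analyticity, there is an integer $l$ such that at almost every $X_0$ we have $f_1(X_0)\neq0$ and the partial derivatives of $(f_2/f_1,\dots,f_{2d}/f_1)$ of orders $1$ to $l$ span $\R^{2d-1}$. Fix such an $X_0$. The next lemma is then the case of equal weights of \cite[Proposition~2.3]{KM}, with $b=1/(dl)$.

\begin{lemma}[Kleinbock and Margulis]\label{l6}
There is a ball $U_0$ centred at $X_0$ such that for all $Q\ge1$ and $\epsilon>0$ the set of $X\in U_0$ for which the lattice
\begin{equation}\label{lat}
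\big\{\big(Q^{2d-1}\,q\cdot\vv f(X),\ q_2/Q,\dots,q_{2d}/Q\big):q\in\Z^{2d}\big\}
\end{equation}
has a non-zero vector shorter than $\epsilon$ has measure $\ll\epsilon^{b}$.
\end{lemma}

Rescale $\lambda_\pm$ so that $\ell_{\lambda_\pm}(X_0)=\frac12$, and let $y_0=(\lambda_+,\lambda_-)\in\R^{2d}$. By (F1), the function $y_0\cdot\vv f=\ell_{\lambda_+}-\ell_{\lambda_-}$ has non-zero gradient at $X_0$. Choose a unit vector $\vv e$, a ball $\Omega$ centred at $y_0$ and a closed ball $U$ centred at $X_0$ such that $2U\subset U_0$ and
\begin{equation}\label{trans}
|f_1(X)|\gg1,\qquad\partial_{\vv e}(y\cdot\vv f)(X)\asymp1\qquad(X\in2U,\ y\in2\Omega).
\end{equation}
Fix $0<\ve<1/10$ so small that $(a\lambda_+,a'\lambda_-)$ is interior to $\Omega$ whenever $|a-1|,|a'-1|\le2\ve$. Shrinking $U$, we may assume that $|2\ell_{\lambda_\pm}-1|<\ve/10$ on $2U$. From now on the implied constants may depend on all these choices, but the exponents of $\log L$ depend only on $g$.

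\subsection{Two families of curves}

Fix a smooth function $w\ge0$ with integral $1$ that is supported in $[-1,1]$ and positive on $[-\frac12,\frac12]$. Put $w_t(x)=t^{-1}w(x/t)$. For $q\in\Z^{2d}$ let $F_q=q\cdot\vv f/L$. Given probability measures $\nu_\pm$ on $\cC\cap V(\tau_\pm)\subset\Z^d$, set $\nu=\nu_+\times\nu_-$ and
$$
D_t(X)=\int w_t(F_q(X))\,d\nu(q).
$$
Our aim is to bound $D_t$ from below for $t$ as in \eqref{range}. We start at a much larger scale.

\begin{lemma}\label{l7}
There are $A_0,A_1>0$ such that, with
$$
K_0=(\log L)^{A_0},\qquad K=(\log L)^{A_1},\qquad h=K_0^{-1}(\log L)^{-3},
$$
the measures $\nu_\pm$ can be chosen for every large $L$ so that
\begin{itemize}
\item[\rm(a)] every $q=(\alpha,\beta)$ in the support of $\nu$ satisfies \eqref{shape}, $q/L\in\Omega$ and
$$\|\ell_\alpha-\ell_\beta-LF_q\|_{C^1(2U)}\le L^{-2d};$$
\item[\rm(b)] the atoms of $\nu_-$ have mass at most $K_0L^{-d}$, and those of $\nu$ at most $KL^{-2d}$;
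\item[\rm(c)] $D_h(X)\gg1$ for all $X\in U$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $n$ be the least integer with $\vartheta^n\le(\log L)^{-2(d+1)}$ and put $L'=\kappa^{-n}L$. Note that $\kappa^n\le(\log L)^{O(1)}$. Suppose that
$$
\mu\in O_\pm,\qquad |\mu|\ll L',\qquad \pi_\pm(\mu)=aL'\quad\text{with}\quad|a-1|\le2\ve.
$$
By \eqref{power}, $\gamma=\varphi^{\pm n}(\mu)$ satisfies $\gamma/L=a\lambda_\pm+O(\vartheta^n)$. By Lemma~\ref{l2},
$$
\|\ell_\gamma-\gamma\cdot\omega_\pm\|_{C^1(2U)}\ll L\exp(-c(\log L)^2).
$$
In view of \eqref{trans}, property (a) holds provided that $\nu_\pm$ are supported on curves $\gamma$ of this form.

Take a small ball $O'\subset O_-$ around $\lambda_-$ on which $|\pi_--1|<\ve/10$. Let $\nu_-$ be the uniform measure on $\varphi^{-n}(\cC\cap L'O')$. By (F3), its atoms have mass $\ll\kappa^{nd}L^{-d}$. This determines $A_0$, and hence $h$.

The measure $\nu_+$ is built by twisting. Weighted simple closed curves are dense in $\ML$, so we can fix a simple closed curve $\zeta\in O_+$. Let $T$ be the Dehn twist about $\zeta$. In Dehn--Thurston coordinates for a pants decomposition containing $\zeta$, the map $T$ changes the twisting number about $\zeta$ by the intersection number $i(\mu,\zeta)$ and preserves the other coordinates. Hence
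\begin{equation}\label{twist}
\dist\big(T^k\mu,\ k\,i(\mu,\zeta)\,\zeta\big)\ll\|\mu\|\qquad\text{uniformly for }k\ge0.
\end{equation}
Take a non-empty bounded open set $O\subset\ML$ on which $|i(\mu,\zeta)\pi_+(\zeta)-1|<\ve/10$. Put $J=h^{-2}$ and $R=L'/J$. Let $\nu_+$ be the law of $\varphi^nT^k\mu$, where $\mu\in\cC\cap RO$ and the integer $k\in[(1-\ve)J,(1+\ve)J]$ are chosen uniformly and independently. By \eqref{twist}, for large $L$ we have $T^k\mu\in O_+$, $|T^k\mu|\ll L'$ and
$$
\pi_+(T^k\mu)/L'=(1+\theta_\mu)\,k/J+O(1/J),\qquad|\theta_\mu|<\ve/10.
$$
So (a) holds. For each $k$ a given curve arises from at most one $\mu$. By (F3), the atoms of $\nu_+$ therefore have mass $\ll R^{-d}$, which gives (b).

To prove (c), fix $X\in U$, a curve $\mu\in\cC\cap RO$ and a curve $\beta$ in the support of $\nu_-$. Consider $F_q(X)$ with $q=(\varphi^nT^k\mu,\beta)$ as a function of $k$. For large $L$ it is less than $-\ve/5$ at the first value of $k$ and greater than $\ve/5$ at the last. By \eqref{power} and \eqref{twist}, its consecutive values differ by $\ll\kappa^nR/L=1/J$. Hence it lies in $[-h/2,h/2]$ for $\gg hJ$ values of $k$. Averaging over $\mu$ and $\beta$ gives (c).
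\end{proof}

\subsection{The case of large scales}

Put $\Delta=L^{-1/2}$. We pass from $h$ to $\Delta$ by the method that Kaufman \cite{Ka} used for Marstrand's projection theorem.

\begin{lemma}\label{l8}
We have $\int_U|D_\Delta-D_h|\,dX\ll(\log L)^{-3}$.
\end{lemma}

\begin{proof}
For $x\in\R^d$ let $S_\pm(x)=\int e^{2\pi i\gamma\cdot x/L}\,d\nu_\pm(\gamma)$. By Fourier inversion,
$$
D_\Delta-D_h=\int_\R\big(\widehat w(\Delta\xi)-\widehat w(h\xi)\big)\,S_+(\xi\omega_+)\,\overline{S_-(\xi\omega_-)}\,d\xi.
$$
We have $|S_\pm|\le1$, and the bracket is $\ll h|\xi|$. The range $|\xi|>L^{3/4}$ contributes $O(1/L)$, because $\widehat w$ decays rapidly. By Parseval's identity and Lemma~\ref{l7}(b), the integral of $|S_-|^2$ over $[-L/2,L/2]^d$ is at most $K_0$. Since $\omega_-$ is a diffeomorphism, it follows that
$$
\int_U|S_-(\xi\omega_-(X))|^2\,dX\ll K_0|\xi|^{-d}\qquad(1\le|\xi|\le L^{3/4}).
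$$
Using the Cauchy--Schwarz inequality and $d\ge6$, we get
$$
\int_U|D_\Delta-D_h|\,dX\ll L^{-1}+h+hK_0^{1/2}\int_1^\infty\xi^{1-d/2}\,d\xi\ll(\log L)^{-3}.\qedhere
$$
\end{proof}

\subsection{The case of small scales}

Put $\eta=K^{-2}(\log L)^{-3}$. As in the work of Beresnevich and Yang \cite{BY}, we count lattice points outside an exceptional set that is controlled by quantitative non-divergence. Fix a smooth function $W\ge0$ supported in $2\Omega$ with $W\ge1$ on $\Omega$, and a smooth function $\rho\ge0$ supported in the interior of $2U$ with $\rho\ge1$ on $U$. Define
$$
D^*_t(X)=L^{-2d}\sum_{q\in\Z^{2d}}W(q/L)\,w_t(F_q(X)),\qquad I_t(X)=\int W(y)\,w_t(y\cdot\vv f(X))\,dy.
$$
Then $D_t\le KD_t^*$ by Lemma~\ref{l7}, and $I_t\ll1$ on $2U$.

\begin{lemma}\label{l9}
Let $C_1$ be large enough and let $t$ satisfy \eqref{range}. Then there is a set $\mathcal B\subset2U$ of measure $\ll\eta$ such that for every $X\in2U\setminus\mathcal B$
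\begin{equation}\label{c1}
D_t^*(X)=I_t(X)+O(\eta)
\end{equation}
and, for every $q$ in the support of $\nu$,
\begin{equation}\label{c2}
\int_{\{q'\,:\,|\nabla F_q(X)\wedge\nabla F_{q'}(X)|\le2\eta\}}w_t(F_{q'}(X))\,d\nu(q')\ll K\eta.
\end{equation}
With $\Delta$ in place of $t$, both estimates hold for all $X\in2U$. Furthermore,
\begin{equation}\label{c3}
\int_{\mathcal B}\rho\,D_t\,dX\ll K\eta.
\end{equation}
\end{lemma}

\begin{proof}
Consider the linear map $\Gamma:y\mapsto(y\cdot\vv f(X)/t,\,y_2,\dots,y_{2d})$ and the lattice $\Lambda=\Gamma(L^{-1}\Z^{2d})$. This lattice equals $(tL^{2d})^{-1/(2d)}$ times the lattice \eqref{lat} with $Q=t^{-1/(2d)}$, and the latter has covolume $\asymp1$. Let $\mathcal B$ be the part of $2U$ in the exceptional set of Lemma~\ref{l6} for $\epsilon=\eta^{1/b}$. If $X\notin\mathcal B$, then by Minkowski's second theorem $\Lambda$ has a fundamental parallelepiped of diameter
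$$
\ll(tL^{2d})^{-1/(2d)}\,\eta^{-2d/b}\le\eta,
$$
provided that $C_1$ is large enough. If $t$ is replaced by $\Delta$, the image of the standard basis gives a parallelepiped of diameter $\ll L^{-1/2}\le\eta$ for every $X$.

As a function of $\Gamma y$, the product $W(y)w(y\cdot\vv f/t)$ has bounded support and bounded Lipschitz constant. Comparing its sum over $\Lambda$ with its integral gives \eqref{c1}.

In the same way, for any convex set $Y\subset\{y\in\Omega:|y\cdot\vv f(X)|\le t\}$,
$$
L^{-2d}\,\#\{q'\in\Z^{2d}:q'/L\in Y\}\ll\operatorname{vol}(Y)+t\eta.
$$
Let $Y$ be cut out by the further condition $|\nabla F_q\wedge\nabla(y\cdot\vv f)|\le2\eta$. We have $|\nabla F_q|\gg1$ by \eqref{trans}, and $D\omega_+$ has a bounded inverse. Hence the linear map $y\mapsto\nabla F_q\wedge\nabla(y\cdot\vv f)$ has $d-1\ge2$ singular values $\gg1$, and its restriction to the hyperplane $\vv f(X)^\perp$ has norm $\gg1$. Thus every section of $Y$ parallel to that hyperplane lies in a slab of width $\ll\eta$, and $\operatorname{vol}(Y)\ll t\eta$. Now \eqref{c2} follows from Lemma~\ref{l7}(b).

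Finally, by \eqref{trans} we may use $y\cdot\vv f$ as one of the coordinates on $2U$. This shows that $y\mapsto\int\rho\,w_t(y\cdot\vv f)\,dX$ is bounded and Lipschitz on $2\Omega$, uniformly in $t$. Therefore
$$
\int\rho\,D_t^*\,dX=\int\rho\,I_t\,dX+O(1/L).
$$
Subtracting the integrals over $2U\setminus\mathcal B$ and using \eqref{c1}, we get
$$
\int_{\mathcal B}\rho\,D^*_t\,dX=\int_{\mathcal B}\rho\,I_t\,dX+O(\eta)\ll\eta.
$$
This proves \eqref{c3}.
\end{proof}

\begin{lemma}\label{l10}
In the setting of Lemma~\ref{l9}, we have $\int_{U\setminus\mathcal B}(D_t-D_\Delta)^2\,dX\ll(\log L)^{-3}$.
\end{lemma}

\begin{proof}
Let $z=w_t-w_\Delta$. Take a smooth function $\chi:\R\to[0,1]$ that equals $0$ on $(-\infty,1]$ and $1$ on $[4,\infty)$, and put $\chi_{q,q'}=\chi(|\nabla F_q\wedge\nabla F_{q'}|^2/\eta^2)$. Write $(D_t-D_\Delta)^2=P_1+P_2$, where
$$
P_1=\iint\chi_{q,q'}\,z(F_q)\,z(F_{q'})\,d\nu(q)\,d\nu(q')
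$$
and $P_2$ is the same integral with $1-\chi_{q,q'}$ in place of $\chi_{q,q'}$.

\medskip

\noindent$\bullet$ ~\emph{Nearly parallel gradients.} Outside $\mathcal B$ we have $D_t+D_\Delta\ll K$ by \eqref{c1}. Together with \eqref{c2} this gives $|P_2|\ll K^2\eta$ on $2U\setminus\mathcal B$.

\medskip

\noindent$\bullet$ ~\emph{Transverse gradients.} Fix $F=F_q$ and $G=F_{q'}$. On the support of $\chi_{q,q'}$ the vector field
$$
\vv v=\frac{|\nabla G|^2\,\nabla F-(\nabla F\cdot\nabla G)\,\nabla G}{|\nabla F\wedge\nabla G|^2}
$$
satisfies $\vv v\cdot\nabla F=1$ and $\vv v\cdot\nabla G=0$. Since $z$ has integral zero, it has a primitive $Z$ supported in $[-\Delta,\Delta]$, and $|Z|\le1$. Integration by parts gives
$$
\int\rho\,\chi_{q,q'}\,z(F)\,z(G)\,dX=-\int\operatorname{div}(\rho\,\chi_{q,q'}\vv v)\,Z(F)\,z(G)\,dX.
$$
The divergence is $\ll\eta^{-O(1)}$. Its support is covered by $O(\eta^{-d})$ cubes of side a small multiple of $\eta$. On each of them $F$, $G$ and $d-2$ orthonormal linear forms are coordinates with Jacobian $\gg\eta$. As $\int|Z|\le2\Delta$ and $\int|z|\le2$, the integral is $\ll\eta^{-O(1)}\Delta\ll\eta$. Averaging over $q$ and $q'$, we obtain $|\int\rho P_1\,dX|\ll\eta$.

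\medskip

It remains to remove $\mathcal B$ from the last integral. Since $w\ge0$, we have $P_1\ge-2D_tD_\Delta$ everywhere, and $D_\Delta\ll K$ throughout $2U$. Hence $-\int_{\mathcal B}\rho P_1\,dX\le O(K^2\eta)$ by \eqref{c3}. Altogether
$$
\int_{2U\setminus\mathcal B}\rho\,(D_t-D_\Delta)^2\,dX\ll K^2\eta=(\log L)^{-3}.\qedhere
$$
\end{proof}

\subsection{Proof of Proposition~\ref{p1} and Theorems~\ref{t1}--\ref{t3}}

By Lemmas~\ref{l7}(c), \ref{l8}, \ref{l9} and~\ref{l10} and Chebyshev's inequality, there is a constant $c>0$ such that for each $t$ in \eqref{range} the set $\{X\in U:D_t(X)<c\}$ has measure $\ll(\log L)^{-3}$. For $L=2^j$ there are $O(j)$ dyadic values of $t$, and $\sum j^{-2}<\infty$. So for almost every $X\in U$ we have $D_t(X)\ge c$ for all large $j$ and all these $t$.

By Lemma~\ref{l7}(b), there are then $\gg tL^{2d}/K$ points $q=(\alpha,\beta)$ in the support of $\nu$ with $|F_q(X)|\le t$. By Lemma~\ref{l7}(a), they satisfy \eqref{shape} and $|\ell_\alpha(X)-\ell_\beta(X)|\le2tL$. Taking $C_1>A_1$ proves Proposition~\ref{p1}.

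Note that \eqref{shape} forces $\alpha\ne\beta$, and that countably many of the balls $U$ cover almost all of $\cT$. Let $C=C_1+4$. Given $L$ and $\delta$ as in Theorem~\ref{t2}, apply the proposition with dyadic numbers $L_1\in(L/2,L]$ and $t$ such that $\delta/4<tL_1\le\delta/2$. This gives the lower bound in Theorem~\ref{t2}. Its case $\delta=L^{1-2d}(\log L)^C$ gives the upper bound in Theorem~\ref{t1}.

Finally, suppose that the second series in Theorem~\ref{t3} diverges. Since $\Psi$ is monotonic, there are infinitely many $L=2^j$ with
\begin{equation}\label{big}
(\Psi(L)/L)^\sigma\ge L^{-2d}(\log L)^{C_1+1}.
\end{equation}
If $\sigma=1$, Proposition~\ref{p1} with the least admissible $t$ shows at once that $\cL(\Psi)$ has full measure.

Let $\sigma<1$, and take $U\subset B$ as in the proposition. Consider a line parallel to $\vv e$. For each $L$ satisfying \eqref{big} and each pair $\alpha,\beta\in\cC$ satisfying \eqref{shape}, the function $\ell_\alpha-\ell_\beta$ has at most one zero on this line in $2U$. Surround that zero by an interval of radius $r=c'\Psi(L)/L$. If $c'>0$ is small enough, then \eqref{psi} holds on the part of this interval in $2U$.

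By Proposition~\ref{p1}, \eqref{shape} and Fubini's theorem, the following holds for almost every such line. Almost every point of the line in $U$ lies, for all large $L$, within $O(L^{-2d}(\log L)^{C_1})$ of one of these zeros. By \eqref{big}, it therefore lies in infinitely many of the concentric intervals of radius $r^\sigma$. Under precisely this hypothesis, the Mass Transference Principle \cite[Theorem~2]{BV1} asserts that the points lying in infinitely many of the original intervals form a set of infinite $\cH^\sigma$-measure.

Thus the Borel set $\cL(\Psi)\cap U$ has infinite $\cH^\sigma$-measure on a family of parallel lines of positive measure. By the slicing lemma \cite[Lemma~4]{BV2}, any such set has infinite $\cH^{d-1+\sigma}$-measure. Together with \S\ref{conv}, this completes the proofs of Theorems~\ref{t1}--\ref{t3}. \qed

{\small
\begin{thebibliography}{99}

\bibitem{BCK} H.~Baik, I.~Choi and D.~M.~Kim, \emph{Simple length spectra as moduli for hyperbolic surfaces and rigidity of length identities}, arXiv:2012.05652.

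\bibitem{BV1} V.~Beresnevich and S.~Velani, \emph{A mass transference principle and the Duffin--Schaeffer conjecture for Hausdorff measures}, Ann. of Math. 164 (2006).

\bibitem{BV2} V.~Beresnevich and S.~Velani, \emph{Schmidt's theorem, Hausdorff measures, and slicing}, Int. Math. Res. Not. (2006).

\bibitem{BY} V.~Beresnevich and L.~Yang, \emph{Khintchine's theorem and Diophantine approximation on manifolds}, Acta Math. 231 (2023).

\bibitem{BS} J.~Birman and C.~Series, \emph{Geodesics with bounded intersection number on surfaces are sparsely distributed}, Topology 24 (1985).

\bibitem{BBRR} V.~Blomer, J.~Bourgain, M.~Radziwi\l\l{} and Z.~Rudnick, \emph{Small gaps in the spectrum of the rectangular billiard}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).

\bibitem{B1} F.~Bonahon, \emph{Shearing hyperbolic surfaces, bending pleated surfaces and Thurston's symplectic form}, Ann. Fac. Sci. Toulouse Math. 5 (1996).

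\bibitem{B2} F.~Bonahon, \emph{Geodesic laminations with transverse H\"older distributions}, Ann. Sci. \'Ec. Norm. Sup\'er. 30 (1997).

\bibitem{DJ} D.~Dolgopyat and D.~Jakobson, \emph{On small gaps in the length spectrum}, J. Mod. Dyn. 10 (2016).

\bibitem{Fr} D.~Fried, \emph{Growth rate of surface homeomorphisms and flow equivalence}, Ergodic Theory Dynam. Systems 5 (1985).

\bibitem{Ka} R.~Kaufman, \emph{On Hausdorff dimension of projections}, Mathematika 15 (1968).

\bibitem{K1} S.~Kerckhoff, \emph{Earthquakes are analytic}, Comment. Math. Helv. 60 (1985).

\bibitem{K2} S.~Kerckhoff, \emph{Lines of minima in Teichm\"uller space}, Duke Math. J. 65 (1992).

\bibitem{KM} D.~Kleinbock and G.~Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. 148 (1998).

\bibitem{LS} F.~Luo and R.~Stong, \emph{Lengths of simple loops on surfaces with hyperbolic metrics}, Geom. Topol. 6 (2002).

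\bibitem{MV} O.~Martio and J.~V\"ais\"al\"a, \emph{Elliptic equations and maps of bounded length distortion}, Math. Ann. 282 (1988).

\bibitem{MP} G.~McShane and H.~Parlier, \emph{Multiplicities of simple closed geodesics and hypersurfaces in Teichm\"uller space}, Geom. Topol. 12 (2008).

\bibitem{MR} G.~McShane and I.~Rivin, \emph{A norm on homology of surfaces and counting simple geodesics}, Int. Math. Res. Not. (1995).

\bibitem{Mir} M.~Mirzakhani, \emph{Growth of the number of simple closed geodesics on hyperbolic surfaces}, Ann. of Math. 168 (2008).

\bibitem{MirP} M.~Mirzakhani and B.~Petri, \emph{Lengths of closed geodesics on random surfaces of large genus}, Comment. Math. Helv. 94 (2019).

\bibitem{PH} R.~Penner and J.~Harer, \emph{Combinatorics of train tracks}, Ann. of Math. Studies 125, Princeton, 1992.

\bibitem{SB} Y.~S\"ozen and F.~Bonahon, \emph{The Weil--Petersson and Thurston symplectic forms}, Duke Math. J. 108 (2001).

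\bibitem{St} B.~Strenner, \emph{Algebraic degrees of pseudo-Anosov stretch factors}, Geom. Funct. Anal. 27 (2017).

\bibitem{Th} W.~Thurston, \emph{Minimal stretch maps between hyperbolic surfaces}, arXiv:math/9801039.

\bibitem{Va} J.~V\"ais\"al\"a, \emph{Lectures on $n$-dimensional quasiconformal mappings}, Lecture Notes in Math. 229, Springer, 1971.

\end{thebibliography}
}

\end{document}
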